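\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\pd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Minimal fillings and length rigidity in pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burago and Ivanov proved that small perturbations of a hyperbolic region are
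strict minimal fillings. We replace closeness to the hyperbolic metric by an
explicit curvature condition that does not depend on the region. It is
$K\le0$ in dimension $2$, it is $-4\le K\le-1$ in dimensions $3$ to $6$, and
it is $-\bigl(1+\sqrt{3/(n-3)}\bigr)^2\le K\le-1$ in dimension $n\ge6$.
The same construction gives a sharp volume inequality for closed manifolds.
In particular, strictly quarter-pinched negatively curved closed manifolds of
dimensions $3$ to $6$ are marked length spectrum rigid.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{Lengths and volumes: a preliminary discussion}

Let $X$ be a Hadamard manifold, that is, a complete simply connected
Riemannian manifold with sectional curvature $K\le0$. Cut a compact region out
of $X$ and glue in another Riemannian manifold without creating any shortcuts.
Can the volume go down?

One expects that it cannot. A natural way to prove this is to map the new
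piece to $X$, fixing the boundary, with Jacobian at most $1$. Real-valued
$1$-Lipschitz functions, such as Busemann functions, can always be extended
from the boundary to the new piece. The difficulty is to assemble a point of
$X$ from the values of the extended functions with no loss in the Jacobian.
Formulas that do this are known for Euclidean spaces and for symmetric spaces
of rank one, and they can be corrected for small perturbations of these
spaces. We give a formula that works directly in variable curvature.

\subsection{Minimal fillings}

All manifolds are smooth and connected, and they need not be orientable.
A \emph{region} is a compact connected domain with smooth boundary.

\begin{definition}
A compact Riemannian manifold $D$ is a \emph{minimal filling} if
$\vol N\ge\vol D$ for every compact Riemannian manifold $N$ such that
$\pd N=\pd D$ and $d_N\ge d_D$ on $\pd D\times\pd D$. It is a \emph{strict}
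minimal filling if equality holds only when the identity of the boundary
extends to an isometry $N\to D$.
\end{definition}

Burago and Ivanov \cite{BI10,BI13} conjectured that all simple manifolds are
strict minimal fillings. For the spaces considered here the expected statement
is the following; compare Croke and Katz \cite[Conjecture 3.9]{CK}.

\begin{conj}\label{conj}
Every region in a Hadamard manifold is a strict minimal filling.
\end{conj}

This is known for Euclidean regions \cite{Gr} and, as a consequence of
\cite{BCG}, for regions in negatively curved symmetric spaces. Burago and
Ivanov treated metrics close to a Euclidean one \cite{BI10} and to a
hyperbolic one \cite{BI13}. Ruan \cite{Ru} extended the latter result to the
other symmetric spaces of rank one. Hershko, Soldevilla Estrada and Song
\cite{HSS} recently treated thin neighborhoods of submanifolds of simple
manifolds, with orientable competitors. In these perturbative results the
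permitted neighborhood is not explicit and depends on the region or the
submanifold. In dimension two, Ivanov \cite{Iv} proved minimality of simple
discs among discs. For an orientable competitor of genus $G$, Chambers
\cite{Ch} obtained the area inequality up to a factor $1+2G/\pi$.

Put
\begin{equation}\label{e:Lambda}
 \Lambda_n=2\quad(3\le n\le6),\qquad
 \Lambda_n=1+\sqrt{\frac3{n-3}}\quad(n\ge6).
\end{equation}
We call a manifold of dimension $n\ge3$ \emph{pinched} if, after rescaling,
its curvature satisfies $-\Lambda_n^2\le K\le-1$.

\begin{theorem}\label{t:filling}
Let $X$ be a pinched Hadamard manifold or an arbitrary Hadamard surface.
Then every region $D\subset X$ is a strict minimal filling.

More precisely, let $N$ be a compact Riemannian manifold with $\pd N=\pd D$
and $d_N\ge d_X$ on $\pd D\times\pd D$. Then $\vol N\ge\vol D$, and in the
case of equality there is an isometry $N\to D$ fixing the boundary.
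\end{theorem}

A metric on a region of $\HH^n$ that is $C^2$-close to the hyperbolic one
extends to a complete metric on $\HH^n$ with curvature close to $-1$. Hence
Theorem \ref{t:filling} contains the main theorem of \cite{BI13}, with two
derivatives in place of three. The hypothesis now involves neither the size of
the region, nor derivatives of the curvature, nor a model metric. Boundary
rigidity follows as in \cite[\S2]{BI13}; for strictly convex regions and
$n\ge3$ it is already known by \cite{SUV}.

The method also gives examples of higher rank.

\begin{theorem}\label{t:products}
The conclusion of Theorem \ref{t:filling} holds for every finite Riemannian
product $X$ whose factors are pinched Hadamard manifolds, Hadamard surfaces,
lines, or symmetric spaces $SL(k,\R)/SO(k)$.
\end{theorem}

Thus Conjecture \ref{conj} is true in dimension two, with no restriction on
the topology of the competitor. In dimensions $n\ge3$ we do not prove it in
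full. Our constant $\Lambda_n$ tends to $1$ as $n\to\infty$, and in high
dimensions our results do not contain those of \cite{Ru}.

\subsection{Closed manifolds}

For a loop $c$ in a closed Riemannian manifold $M$, let $\ell_M(c)$ be the
least length of a loop freely homotopic to $c$. The function $\ell_M$ is the
marked length spectrum of $M$.

\begin{theorem}\label{t:closed}
Let $M$ and $N$ be closed Riemannian $n$-manifolds, with $M$ pinched. Let
$f\colon N\to M$ be a continuous map of nonzero degree mod $2$, for example a
homotopy equivalence. Suppose that $\ell_N(c)\ge\ell_M(f\circ c)$ for every
loop $c$ in $N$. Then $\vol N\ge\vol M$, with equality only if $f$ is
homotopic to an isometry.
\end{theorem}

Nothing is assumed about the curvature of $N$. The problem of proving such an
inequality in negative curvature goes back to \cite{CDS}. The inequality was
known for surfaces \cite{CD,CS}, for locally symmetric $M$ \cite{BCG}, and for
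two metrics close to each other in a $C^k$ norm with $k$ large \cite{GL}.

\begin{corollary}\label{c:mls}
Let $M$ be a closed manifold of dimension $n\ge3$ with
$-\Lambda_n^2<K\le-1$. Every closed negatively curved manifold with the same
marked length spectrum is isometric to $M$, by an isometry that induces the
marking.
\end{corollary}

Burns and Katok \cite{BK} conjectured this for all negatively curved $M$.
The conjecture is known for surfaces \cite{Ot,Cr}, for locally symmetric $M$
\cite{Ha,BCG}, and locally \cite{GL}. To our knowledge, in dimensions $n\ge3$
it has not been known for any open set of metrics $M$ without assuming that
the second metric is close to the first.

\subsection{Plan of the proof}

The outline comes from \cite{BI13}, which in turn builds on \cite{Gr} and is
related to the barycenter method of \cite{BCG}. One extends the Busemann
functions of $X$ to $N$, forms from their values at $y\in N$ a vector field on
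$X$, and lets $F(y)$ be the zero of this field. Then $dF=A^{-1}E$, where $E$
has Jacobian at most $1$ by a trace estimate. Everything depends on the
correction factor $\det A$. In \cite{BI13} it equals $1$ for $\HH^n$, and for
nearby metrics the error is absorbed by an additional shrinking map.

We use a different field. Before averaging over the unit sphere, we take a
\emph{maximum} over the ideal boundary. The resulting function $h$ on the
sphere is a variant of the support function of a convex body, and the field is
a variant of the Steiner point \cite{Sch}. (A maximum over the ideal boundary
also underlies the circumcenter extension of Biswas \cite{Bis}, which gives
bi-Lipschitz bounds under pinching.) The maximum has two effects. First,
$A-I$ acquires a positive term, which outweighs the error caused by variable
curvature. Second, $h$ is semiconvex, and this bounds the error in terms of the
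curvature alone. As a result $\det A\ge1$, and no shrinking map is needed.

Section \ref{s:proof} reduces the theorems to two propositions.
Section \ref{s:general} contains two lemmas that do not involve curvature.
The map is constructed and estimated in Sections
\ref{s:construction}--\ref{s:jacobian}. Surfaces and $SL(k,\R)/SO(k)$ are
treated in Section \ref{s:other}.

\medskip\noindent\emph{Note on notation.}
We write $UT_xX$ for the unit sphere in $T_xX$ and $dv$ for its standard
probability measure. The symbol $v\otimes w$ denotes the operator
$\xi\mapsto\la w,\xi\ra v$. For a linear map $L$ between Euclidean spaces we
put $JL=\sqrt{\det LL^*}$. This is the usual Jacobian when the dimensions
agree.

\section{Proof of the theorems}\label{s:proof}

\begin{definition}
A locally Lipschitz map $F\colon N\to X$ between Riemannian manifolds, possibly
of different dimensions, is a \emph{compression} if at almost every point
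either $J(dF)<1$ or $dF\,dF^*=I$.
\end{definition}

Let $X$ be a pinched Hadamard manifold with ideal boundary $S$. Fix $o\in X$,
and for $s\in S$ let $\Phi_s$ be the Busemann function of $s$ with
$\Phi_s(o)=0$. We call $\phi\colon N\times S\to\R$ \emph{admissible} if each
$\phi(\cdot,s)$ is $1$-Lipschitz and each $\phi(y,\cdot)$ is bounded and lower
semicontinuous.

\begin{proposition}\label{p:main}
For every Riemannian manifold $N$ and every admissible $\phi$ there is a
compression $F\colon N\to X$ with the following properties.

1. If $\phi(y,s)=\Phi_s(x)$ for all $s$, then $F(y)=x$.

2. If an isometry $\gamma$ of $X$ and points $y,y'\in N$ satisfy
$$
 \Phi_{\gamma s}(\gamma x)-\phi(y',\gamma s)=\Phi_s(x)-\phi(y,s)
 \qquad\text{for all $x$ and $s$},
$$
then $F(y')=\gamma F(y)$.
\end{proposition}

\begin{proposition}\label{p:other}
Let $X$ be a Hadamard surface, a line, or $SL(k,\R)/SO(k)$. Let $N$ be a
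compact Riemannian manifold with nonempty boundary. Then every $1$-Lipschitz
map $f\colon(\pd N,d_N)\to X$ extends to a compression $N\to X$.
\end{proposition}

The equality cases rest on a standard fact, compare \cite[Lemma 9.1]{BI10}.
We include a proof because our manifolds have arbitrary topology.

\begin{lemma}\label{l:isometry}
Let $N$ and $D$ be compact Riemannian $n$-manifolds of equal volume. Let
$F\colon N\to D$ be a surjective compression that restricts to a bijection of
the (possibly empty) boundaries. Then $F$ is an isometry.
\end{lemma}

\begin{proof}
By the area formula, $J(dF)=1$ almost everywhere, and $\vol F(U)=\vol U$ for
every open $U\subset N$. So $dF$ is almost everywhere a linear isometry, and
$F$ is $1$-Lipschitz. Let $\omega_n$ be the volume of the Euclidean unit ball.

Suppose that two distinct points have the same image. At least one of them is
interior, so their $r$-balls have total volume at least
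$(\frac32-o(1))\omega_nr^n$ as $r\to0$. Both balls are mapped into a single
$r$-ball, a contradiction. Thus $F$ is a homeomorphism.

Let $y'$ tend to an interior point $y$, and put $r=d(y,y')/2$. The open
$r$-balls around $y$ and $y'$ are disjoint. Hence the union of the $r$-balls
around $F(y)$ and $F(y')$ has volume at least $(2-o(1))\omega_nr^n$. This
forces $d(F(y),F(y'))\ge(2-o(1))r$. Therefore $F^{-1}$ does not increase
lengths of curves in the interior, and so it is $1$-Lipschitz too.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:filling} and \ref{t:products}]
Let $X=X_1\times\dots\times X_j$. The components $f_i\colon\pd N\to X_i$ of the
inclusion $\pd N=\pd D\subset X$ are $1$-Lipschitz with respect to $d_N$. Each
of them extends to a compression $F_i\colon N\to X_i$. For a pinched factor,
apply Proposition \ref{p:main} to
$$
 \phi(y,s)=\min_{z\in\pd N}\bigl(\Phi_s(f_i(z))+d_N(z,y)\bigr),
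$$
which equals $\Phi_s(f_i(y))$ when $y\in\pd N$. For the other factors use
Proposition \ref{p:other}.

Put $F=(F_1,\dots,F_j)$. The matrix $dF\,dF^*$ is positive semidefinite, with
diagonal blocks $dF_i\,dF_i^*$. By Fischer's inequality \cite[\S7.8]{HJ},
$J(dF)\le\prod J(dF_i)$, and if both sides equal $1$, then the off-diagonal
blocks vanish. So $F$ is a compression.

Since $F$ is the identity on the boundary, $F(N)\supset D$. Indeed, $\pd D$ is
not null-homologous mod $2$ in the complement of an interior point of $D$.
Hence
$$
 \vol D\le\int_{F^{-1}(D)}J(dF)\le\vol N .
$$
If equality holds, the open set $F^{-1}(X\setminus D)$ is empty, and
Lemma \ref{l:isometry} applies. Finally, $d_D\ge d_X$, so $D$ is a strict
minimal filling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:closed}]
Let $X$ and $\tilde N$ be the universal covers of $M$ and $N$. The group
$\Gamma=\pi_1(N)$ acts on $\tilde N$, and it acts on $X$ through $f_*$. Let
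$\tilde f\colon\tilde N\to X$ be an equivariant lift of $f$. Because of the
degree assumption, $f_*\Gamma$ has finite index in $\pi_1(M)$. In particular,
$\Gamma$ fixes no point of $X\cup S$. We first show, by a standard argument,
that for some constant $C$
\begin{equation}\label{e:additive}
 d(\tilde f(y),\tilde f(z))\le d(y,z)+C\qquad(y,z\in\tilde N).
\end{equation}

Write $|\gamma|=d(o,\gamma o)$, let $\ell(\gamma)=\lim|\gamma^k|/k$ be the
translation length in $X$, and let $(\cdot\,|\,\cdot)$ be the Gromov product
based at $o$. The space $X$ is $\delta$-hyperbolic for some $\delta$. The
four-point inequality for $o,\gamma o,\gamma^2o,\gamma^{k+1}o$ gives
$$
 \max\{|\gamma^{k-1}|,|\gamma^{k+1}|\}\ge|\gamma^k|+|\gamma^2|-|\gamma|-2\delta .
$$
Induction on $k$ yields
$$
 \ell(\gamma)\ge|\gamma^2|-|\gamma|-2\delta
 =|\gamma|-2(\gamma o\,|\,\gamma^{-1}o)-2\delta .
$$
For every pair $\xi,\eta\in X\cup S$ there is $\sigma\in\Gamma$ with
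$\sigma^{-1}\eta\ne\xi$. Then $(x\,|\,\sigma^{-1}x')$ is bounded for $(x,x')$
near $(\xi,\eta)$. By compactness there are a finite set $\Sigma\subset\Gamma$
and a constant $C_1$ such that
$\min_{\sigma\in\Sigma}(x\,|\,\sigma^{-1}x')\le C_1$ for all $x,x'\in X$.
Taking $x=\gamma o$ and $x'=\gamma^{-1}o$, we find $\sigma\in\Sigma$ with
$\ell(\gamma\sigma)\ge|\gamma|-C_2$, where $C_2$ does not depend on $\gamma$.
On the other hand, for a fixed $o'\in\tilde N$ the hypothesis gives
$$
 \ell(\gamma\sigma)\le d(o',\gamma\sigma o')\le d(o',\gamma o')+C_3 .
$$
Since $N$ is compact, \eqref{e:additive} follows.

Now put
$$
 \phi_0(y,s)=\inf_{z\in\tilde N}\bigl(\Phi_s(\tilde f(z))+d(z,y)\bigr).
$$
By \eqref{e:additive}, this differs from $\Phi_s(\tilde f(y))$ by at most $C$.
Let $\phi$ be the lower semicontinuous envelope of $\phi_0$ in the variable
$s$. It is admissible. The difference $\Phi_{\gamma s}(\gamma x)-\Phi_s(x)$ is
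independent of $x$ and continuous in $s$. Therefore it equals
$\phi(\gamma y,\gamma s)-\phi(y,s)$ for all $y$.

By Proposition \ref{p:main} we obtain an equivariant compression
$\tilde N\to X$. It descends to a compression $F\colon N\to M$, which is
homotopic to $f$ along geodesics and is therefore surjective. Hence
$\vol N\ge\vol M$. In the case of equality, Lemma \ref{l:isometry} shows that
$F$ is an isometry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mls}]
Hamenst\"adt \cite[Theorem A]{Ha} proved that two closed negatively curved
manifolds with the same marked length spectrum have the same volume, provided
that the Anosov splitting of one of them is $C^1$. The splitting is $C^1$ when
$-4<K\le-1$, by Hirsch and Pugh \cite{HP}. Since $\Lambda_n\le2$, the two
manifolds have equal volumes. Apply Theorem \ref{t:closed} to the homotopy
equivalence given by the marking.
\end{proof}

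\section{General computations}\label{s:general}

\subsection{Averages of Lipschitz functions}

The first lemma is a form of the trace estimate of
\cite[Proposition 5.1]{BI13} that needs no differentiability of the individual
functions.

Let $y$ be an interior point of a Riemannian $m$-manifold $N$, and let $W$ be
an $n$-dimensional Euclidean space. Let $(\Omega,\mu)$ be a probability space
and $w\colon\Omega\to W$ a bounded measurable map. Let
$\{G_\alpha\}_{\alpha\in\Omega}$ be a measurable family of $1$-Lipschitz
functions on $N$ that vanish at $y$. For small $\eta\in T_yN$ put
$$
 Y(\eta)=\int_\Omega G_\alpha(\exp_y\eta)\,w(\alpha)\,d\mu(\alpha).
$$

\begin{lemma}\label{l:average}
1. For every linear map $T\colon T_yN\to W$,
$$
 \limsup_{\tau\to0}\ \frac m{\tau^2}\avg_{|\eta|=\tau}\la Y(\eta),T\eta\ra
 \le\int_\Omega|T^*w|\,d\mu .
$$

2. If $\int|w|\,d\mu\le n$ and $Y$ has a differential $E$ at $0$, then either
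$JE<1$ or $EE^*=I$.
\end{lemma}

\begin{proof}
Let $G$ be a Lipschitz function on $T_yN$ and $e\in T_yN$. By the divergence
theorem,
$$
 \frac m{\tau^2}\avg_{|\eta|=\tau}G(\eta)\la\eta,e\ra=\avg_{|\eta|\le\tau}\pd_eG .
$$
Apply this to $e=T^*w(\alpha)$ and $G=G_\alpha\circ\exp_y$, which is
$(1+o(1))$-Lipschitz on the $\tau$-ball, uniformly in $\alpha$. Integrating
over $\Omega$ gives the first assertion.

In the second assertion, the limit on the left equals $\trace(T^*E)$. So
$\trace(T^*E)\le n$ whenever $\|T\|\le1$. This means that the $n$ eigenvalues
of $(EE^*)^{1/2}$ have sum at most $n$. Their product is then less than $1$,
unless they all equal $1$.
\end{proof}

\subsection{A determinant inequality}

\begin{lemma}\label{l:det}
Let $\nu$ be a finite measure on the unit sphere of $\R^n$. Let
$\kappa(v)\ge0$, $\omega(v)\ge0$ and $r(v)\perp v$ be bounded and measurable.
Assume that
$$
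 |r|^2\le\kappa\,\omega,\qquad \zeta:=\frac14\int\omega\,d\nu<1 ,
$$
and put $A=I+\int v\otimes(\kappa v+r)\,d\nu$. Then
$\la A\xi,\xi\ra\ge(1-\zeta)|\xi|^2$ for all $\xi$. Moreover $\det A\ge1$, with
equality only if $A=I$.
\end{lemma}

\begin{proof}
Let $A_0$ be the symmetric part of $A$, with eigenvalues $1+\lambda_i$. Let
$W_-$ be the sum of the eigenspaces with $\lambda_i<0$, and let $W_+$ be its
orthogonal complement. Denote the projections of a vector to $W_\pm$ by
subscripts, and set
$$
 P_\pm=\int\kappa|v_\pm|^2\,d\nu,\qquad
 \zeta_\pm=\frac14\int\frac{|r_\pm|^2}\kappa\,d\nu,\qquad
 m=\frac12\int\la v_+,r_+\ra\,d\nu ,
$$
with the convention $0/0=0$. Then $\zeta_++\zeta_-\le\zeta$. Since $r\perp v$,
we also have $m=-\frac12\int\la v_-,r_-\ra\,d\nu$. Therefore
$$
 \sum_{\lambda_i<0}\lambda_i=P_--2m,\qquad
 \sum_{\lambda_i\ge0}\lambda_i=P_++2m,\qquad
 m^2\le P_\pm\zeta_\pm ,
$$
the last by the Cauchy--Schwarz inequality. In particular
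$P_--2m\ge-\zeta_-\ge-\zeta$, which proves the first assertion.

Since $A_0$ is positive definite, $\det A\ge\det A_0$. Indeed,
$A_0^{-1/2}AA_0^{-1/2}$ is the identity plus a skew-symmetric matrix.

Suppose that $W_-\ne0$. Then $m>0$, hence $\zeta_\pm>0$. Put
$\varepsilon=1-\zeta_+-\zeta_->0$. Using $P_\pm\ge m^2/\zeta_\pm$ and then the
Cauchy--Schwarz inequality, we get
\begin{align*}
 \det A_0&\ge(1+P_--2m)(1+P_++2m)\\
 &\ge\Bigl(\varepsilon+\zeta_++\frac{(\zeta_--m)^2}{\zeta_-}\Bigr)
     \Bigl(\varepsilon+\frac{(\zeta_++m)^2}{\zeta_+}+\zeta_-\Bigr)\\
 &>\bigl(\varepsilon+(\zeta_++m)+(\zeta_--m)\bigr)^2=1 .
\end{align*}
The last inequality is strict because $\varepsilon>0$ and $m>0$.

If $W_-=0$, then $\det A_0\ge1+\sum\lambda_i=1+\int\kappa\,d\nu\ge1$. Equality
forces $\kappa=0$ almost everywhere, hence $r=0$ almost everywhere, and so
$A=I$.
\end{proof}

\section{The construction}\label{s:construction}

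In this section and the next two we prove Proposition \ref{p:main}. Let
$n=\dim X\ge3$, and put
\begin{equation}\label{e:constants}
 p=\frac n2,\qquad t=\Lambda_n-1\in(0,1],\qquad
 a=\frac{4+t}{4+3t},\qquad b=(1+t)a .
\end{equation}
Rescale the metrics of $X$ and $N$, and the function $\phi$, by a common factor
so that $-b^2\le K\le-a^2$ on $X$. Note that $a<1<b$.

We use the following standard facts about Busemann functions \cite{HI}. Each
$\Phi_s$ is $C^2$. The vector $\theta_s(x)=-\grad\Phi_s(x)$ has length $1$, and
$s\mapsto\theta_s(x)$ is a homeomorphism $S\to UT_xX$. The Hessian of $\Phi_s$
annihilates $\theta_s$, and its eigenvalues on $\theta_s^\perp$ lie in $[a,b]$.
The function $\Phi_s$, its gradient and its Hessian are continuous in $(x,s)$.
(The Hessian at $x$ is a uniform limit of Hessians of distance functions from
points receding along the ray from $x$ to $s$.) Thus the symmetric operator
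$$
 B_s=\nabla^2\Phi_s+\theta_s\otimes\theta_s-I
$$
annihilates $\theta_s$ and has eigenvalues in $[a-1,b-1]$ on $\theta_s^\perp$.

\begin{definition}
For $x\in X$, $y\in N$ and $v\in UT_xX$ put
\begin{gather}
 u_s(x,y)=e^{\Phi_s(x)-\phi(y,s)},\qquad
 h(x,v,y)=\max_{s\in S}\ u_s(x,y)\Bigl(\la\theta_s(x),v\ra-\frac12\Bigr),
 \label{e:h}\\
 Z(x,y)=\int_{UT_xX}h^p\,dv,\qquad
 V(x,y)=\int_{UT_xX}h^p\,v\,dv\in T_xX .\label{e:V}
\end{gather}
\end{definition}

The supremum in \eqref{e:h} is positive, because $\theta_s=v$ for some $s$. It
is attained, because $u_s$ is upper semicontinuous in $s$. The functions under
the maximum are locally Lipschitz in $(x,v,y)$, uniformly in $s$, so $h$ is
locally Lipschitz. Moreover, $\log h$ is $1$-Lipschitz in $y$.

\begin{lemma}\label{l:unique}
Fix $x$ and $y$. For almost every $v$ the maximum in \eqref{e:h} is attained at
a unique $s$. If $v$ is such a vector, $(x_k,v_k,y_k)\to(x,v,y)$, and $s_k$ are
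corresponding maximizers, then $s_k\to s$ and
$u_{s_k}(x_k,y_k)\to u_s(x,y)$.
\end{lemma}

\begin{proof}
Let $v$ be a point where $h$ is differentiable as a function on the sphere, and
let $\nabla h$ be its gradient there. If $s$ is a maximizer, then
$z=u_s\theta_s$ satisfies
\begin{equation}\label{e:z}
 z-\la z,v\ra v=\nabla h,\qquad \la z,v\ra-\tfrac12|z|=h .
\end{equation}
The function $\tau\mapsto\tau-\frac12\sqrt{\tau^2+|\nabla h|^2}$ is strictly
increasing. So these equations determine $z$, and hence $s$.

By continuity of $h$ and semicontinuity of $\phi$, every limit point of $s_k$
is a maximizer for $(x,v,y)$. So $s_k\to s$. The last assertion follows from
the equality $u_{s_k}=h/(\la\theta_{s_k},v_k\ra-\frac12)$.
\end{proof}

For fixed $x$ and $y$, we write $u$, $\theta$ and $B$ for the values of $u_s$,
$\theta_s$ and $B_s$ at the maximizer. These are functions of $v$, defined
almost everywhere. We also put
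\begin{equation}\label{e:cq}
 c=\la\theta,v\ra\in\bigl(\tfrac12,1\bigr],\qquad
 q=\frac uh=\frac1{c-\frac12},\qquad
 d\mu=\frac{h^p\,dv}Z .
\end{equation}
The function $q$ is bounded, and $\mu$ is a probability measure on $UT_xX$. By
\eqref{e:z},
\begin{equation}\label{e:gradh}
 \nabla h=u(\theta-cv).
\end{equation}

\begin{lemma}\label{l:derivative}
The field $V$ is $C^1$ in $x$, and its covariant derivative is jointly
continuous in $(x,y)$. This derivative is $\nabla_\xi V=-\frac Z2A\xi$, where
\begin{equation}\label{e:A}
 A=I+n\int v\otimes\Bigl(\frac32(1-c)v+Bv\Bigr)\,q\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Move $x$ along a geodesic with initial velocity $\xi$, and transport $v$ in
parallel. For each $s$ we have
$$
 \pd_\xi u_s=-u_s\la\theta_s,\xi\ra,\qquad
 \nabla_\xi(u_s\theta_s)=-u_s(\xi+B_s\xi).
$$
An increment of $h$ lies between the increments of the two functions in
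\eqref{e:h} that are maximal at the two endpoints. So by Lemma \ref{l:unique},
for almost every $v$,
$$
 \pd_\xi h=-u\,\la v+Bv-\tfrac12\theta,\ \xi\ra .
$$
By dominated convergence, $\nabla_\xi V=-\frac Z2A\xi$ with
\begin{equation}\label{e:A0}
 A=n\int v\otimes\bigl(v+Bv-\tfrac12\theta\bigr)\,q\,d\mu .
\end{equation}
Lemma \ref{l:unique} and dominated convergence also show that $A$ is continuous
in $(x,y)$. Since $V$ is locally Lipschitz, it is $C^1$ in $x$.

For every Lipschitz function $\psi$ on the unit sphere,
$$
 \int\psi\,(n\,v\otimes v-I)\,dv=\int v\otimes\nabla\psi\,dv .
$$
This is the divergence theorem for the tangent fields
$\psi\,\la v,\eta\ra(\xi-\la\xi,v\ra v)$. Take $\psi=h^p/Z$, and use
\eqref{e:gradh} together with $q(c-\frac12)=1$. We get
$$
 I=n\int v\otimes\Bigl(\bigl(c-\tfrac12\bigr)v-\tfrac12(\theta-cv)\Bigr)\,q\,d\mu .
$$
Subtracting this from \eqref{e:A0} gives \eqref{e:A}.
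\end{proof}

The exponent $n/2$ in \eqref{e:V} was matched with the shift $1/2$ in
\eqref{e:h} so that the terms containing $\theta$ cancel in this subtraction.
In $\HH^n$ we have $B=0$, and \eqref{e:A} shows at once that $A\ge I$.

\section{Estimating the correction factor}\label{s:correction}

\begin{proposition}\label{p:A}
For all $x$ and $y$ we have $\la A\xi,\xi\ra\ge|\xi|^2/91$ and $\det A\ge1$.
If $\det A=1$, then $A=I$.
\end{proposition}

We deduce this from Lemma \ref{l:det} and two estimates. The first does not
involve the curvature bounds.

\begin{lemma}\label{l:q}
Let $\bar q=\int q\,d\mu$. Then $\bar q<16/3$ for all $n\ge3$, and
$\bar q<13/3$ for $n\ge6$.
\end{lemma}

\begin{proof}
As a function on the sphere, $h$ is a supremum of a bounded family of affine
functions, so it is semiconvex. Its distributional Laplacian is therefore a
measure with nonnegative singular part. The density of the absolutely
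continuous part is the trace of the Alexandrov Hessian. At the point $v$, the
function $h$ is touched from below by
$v'\mapsto u(\la\theta,v'\ra-\frac12)$, whose Laplacian at $v$ is $-(n-1)uc$.
Hence
$$
 \Delta h\ge-(n-1)uc
$$
in the sense of measures. Multiply by the positive Lipschitz function $h^{p-1}$
and integrate by parts. By \eqref{e:gradh},
$$
 (p-1)\int q^2(1-c^2)\,d\mu\le(n-1)\int qc\,d\mu .
$$
Here $qc=1+\frac q2$ and $q^2(1-c^2)=\frac34q^2-q-1$. Since
$\int q^2\,d\mu\ge\bar q^{\,2}$, we obtain
$$
 3\bar q^{\,2}-4\bar q-4\le\frac{4(n-1)}{n-2}\,(\bar q+2).
$$
For $n\ge3$ this gives $3\bar q^{\,2}-12\bar q-20\le0$, and for $n\ge6$ it gives
$3\bar q^{\,2}-9\bar q-14\le0$. The stated bounds follow.
\end{proof}

\begin{lemma}\label{l:B}
Put $\lambda=\dfrac{12t^2}{(4+3t)(12+t)}$. For every unit vector
$e\perp\theta$ and every $k\in[1,\frac43]$,
$$
 |Be|^2\le\lambda\bigl(1+k\la Be,e\ra\bigr).
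$$
\end{lemma}

\begin{proof}
After diagonalizing $B$, it suffices to check that
$\beta^2\le\lambda(1+k\beta)$ for $\beta\in[a-1,b-1]$. By convexity it is enough
to consider the endpoints. The worst values of $k$ there are $\frac43$ and $1$,
respectively. From \eqref{e:constants} we compute
$$
 \frac{(1-a)^2}{1-\frac43(1-a)}=\lambda,\qquad
 \frac{(b-1)^2}b=\frac{t^2(2+t)^2}{(4+3t)(1+t)(4+t)} .
$$
The second quantity is at most $\lambda$ exactly when
$(2+t)^2(12+t)\le12(1+t)(4+t)$. This reduces to $t^2+4t\le8$, which is true.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:A}]
Write $v=c\theta+\sqrt{1-c^2}\,e$, where $e$ is a unit vector orthogonal to
$\theta$. Put $k=\frac23(1+c)\in[1,\frac43]$. Decompose
$$
 \tfrac32(1-c)v+Bv=\kappa v+r,\qquad r\perp v .
$$
Since $B$ is symmetric and $B\theta=0$,
$$
 \kappa=\tfrac32(1-c)+(1-c^2)\la Be,e\ra
 =\tfrac32(1-c)\bigl(1+k\la Be,e\ra\bigr).
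$$
By Lemma \ref{l:B}, $\kappa\ge0$ and
$$
 |r|^2\le|Bv|^2=(1-c^2)|Be|^2\le\lambda k\,\kappa .
$$
So \eqref{e:A} has the form considered in Lemma \ref{l:det}, with
$d\nu=nq\,d\mu$ and $\omega=\lambda k$. As $kq=q+\frac23$, we have
\begin{equation}\label{e:zeta}
 4\zeta=n\lambda\bigl(\bar q+\tfrac23\bigr).
\end{equation}

If $3\le n\le5$, then $t=1$ and $\lambda=\frac{12}{91}$. By Lemma \ref{l:q},
$4\zeta<5\cdot\frac{12}{91}\cdot6=\frac{360}{91}$.

If $n\ge6$, then $nt^2=3(1+t^2)$, and so
$$
 n\lambda=\frac{36(1+t^2)}{48+40t+3t^2}\le\frac{72}{91}.
$$
The last inequality is equivalent to $(t-1)(17t+1)\le0$. By Lemma \ref{l:q},
again $4\zeta<\frac{72}{91}\cdot5=\frac{360}{91}$.

In both cases $\zeta<\frac{90}{91}$, and Lemma \ref{l:det} applies.
\end{proof}

\begin{remark}
The value of $\Lambda_n$ matters only through the inequality $\zeta<1$, which
holds with room to spare. So $\Lambda_n$ can be slightly increased in Theorems
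\ref{t:filling}--\ref{t:closed}. These theorems then also cover all metrics
close to the complex hyperbolic ones in real dimensions $4$ and $6$. The factor
$n$ in \eqref{e:zeta} is what prevents this argument from giving a constant
independent of the dimension.
\end{remark}

\section{Estimating the Jacobian}\label{s:jacobian}

\begin{lemma}\label{l:zero}
For every $y\in N$ the field $V(\cdot,y)$ has a unique zero $F(y)$. The map
$F\colon N\to X$ is locally Lipschitz.
\end{lemma}

\begin{proof}
For every $x$ there is an $s$ with $\Phi_s(x)=d(o,x)\ge0$. Using only this $s$
in \eqref{e:h}, we see that
$$
 Z(x,y)\ge Z_0(y):=c_n\exp\bigl(-p\sup_s|\phi(y,s)|\bigr),
$$
where $c_n>0$ depends only on $n$. By Lemma \ref{l:derivative} and Proposition
\ref{p:A}, along every unit speed geodesic $\gamma$ we have
\begin{equation}\label{e:monotone}
 \frac d{d\tau}\la V(\gamma(\tau),y),\dot\gamma(\tau)\ra\le-\frac{Z_0(y)}{182}.
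\end{equation}
Thus $V(\cdot,y)$ points inward on large spheres, and so it has a zero. By
\eqref{e:monotone} the zero is unique.

Let $x=F(y)$. Apply \eqref{e:monotone} to $V(\cdot,y')$ on the geodesic from $x$
to $F(y')$. Since $\log h$ is $1$-Lipschitz in $y$,
$$
 \frac{Z_0(y')}{182}\,d(x,F(y'))\le|V(x,y')-V(x,y)|
 \le Z(x,y)\bigl(e^{p\,d(y,y')}-1\bigr).
$$
The functions $Z_0$ and $Z$ are positive and continuous. So $F$ is continuous,
and then the same inequality shows that it is locally Lipschitz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
If $\phi(y,s)=\Phi_s(x)$ for all $s$, then $u_s(x,y)=1$ and
$h(x,\cdot,y)\equiv\frac12$. So $V(x,y)=0$, which is the first property. The
second holds because $V$ is defined in terms of the functions $u_s$ and the
metric alone. It remains to show that $F$ is a compression.

Let $y$ be an interior point at which $F$ is differentiable. Put $x=F(y)$ and
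$L=d_yF$, and evaluate $A$, $Z$ and $\mu$ at $(x,y)$. We have $V(F(y'),y')=0$
for all $y'$, and the derivative of $V$ in the first variable is jointly
continuous. Therefore
$$
 \frac2Z\,V(x,\exp_y\eta)=AL\eta+o(|\eta|).
$$
On the other hand, the functions $G_v=\log h(x,v,\cdot)-\log h(x,v,y)$ are
$1$-Lipschitz and vanish at $y$. Since $V(x,y)=0$,
$$
 \frac2Z\,V(x,y')=2\int\bigl(e^{pG_v(y')}-1\bigr)v\,d\mu
 =\int G_v(y')\,nv\,d\mu+O\bigl(d(y,y')^2\bigr).
$$
So Lemma \ref{l:average} applies with $w(v)=nv$ and $E=AL$. It shows that
$JE<1$ or $EE^*=I$. By Proposition \ref{p:A},
$$
 JL=\frac{JE}{\det A}\le1 .
$$
If $JL=1$, then $EE^*=I$ and $A=I$, hence $LL^*=I$.
\end{proof}

\section{The remaining factors}\label{s:other}

We now prove Proposition \ref{p:other}. For a line it is the usual extension
theorem for Lipschitz functions.

\subsection{Surfaces}

Let $X$ be a Hadamard surface. For $v\in UT_xX$, let $\rho_v\colon X\to\R$ be
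the signed distance to the complete geodesic through $x$ orthogonal to $v$. It
is taken to be positive on the side into which $v$ points. This function is
$1$-Lipschitz. It is one of the global Fermi coordinates of the geodesic, so it
depends smoothly on $v$.

Let $\gamma$ be a unit speed geodesic and $v(\tau)$ a parallel unit field along
it. The number $c=\la\dot\gamma,v\ra$ is constant. The geodesics orthogonal to
$v(\tau)$ form a variation. The normal component of its Jacobi field is $cj$,
where
$$
 j''=-Kj,\qquad j(0)=1,\qquad j'(0)=0 .
$$
Since $K\le0$, we have $j\ge1$ everywhere. By the first variation formula,
$\frac d{d\tau}\rho_{v(\tau)}(z)=-cj$, with $j$ evaluated at the foot of the
perpendicular from $z$. Hence, on all of $X$,
\begin{equation}\label{e:rho}
 c\,\bigl(\rho_{v(\tau)}-\rho_{v(0)}\bigr)\le-c^2\tau\qquad(\tau\ge0).
\end{equation}

Define
$$
 g_v(y)=\min_{z\in\pd N}\bigl(\rho_v(f(z))+d_N(z,y)\bigr),\qquad
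 V(x,y)=2\int_{UT_xX}g_v(y)\,v\,dv .
$$
Each $g_v$ is a $1$-Lipschitz extension of $\rho_v\circ f$, and $V$ is
continuous. Inequality \eqref{e:rho} is uniform on $X$, so it also holds with
$g$ in place of $\rho$. Integrating over $v$, we get
\begin{equation}\label{e:monotone2}
 \la V(\gamma(\tau),y),\dot\gamma(\tau)\ra
 \le\la V(\gamma(0),y),\dot\gamma(0)\ra-\tau .
\end{equation}
As in Lemma \ref{l:zero}, the field $V(\cdot,y)$ has a unique zero $F(y)$. If
$y\in\pd N$, then $g_v(y)=0$ for all $v\in UT_{f(y)}X$, so $F(y)=f(y)$.

Let $x=F(y)$ and $\xi=\exp_x^{-1}F(y')$. By \eqref{e:monotone2},
$$
 |\xi|^2\le\la V(x,y'),\xi\ra,\qquad\text{where}\quad
 V(x,y')=2\int\bigl(g_v(y')-g_v(y)\bigr)v\,dv .
$$
In particular, $F$ is $2$-Lipschitz. Suppose that $F$ has a differential $L$ at
an interior point $y$. Then
$$
 |L\eta|^2\le\la V(x,\exp_y\eta),L\eta\ra+o(|\eta|^2).
$$
Average over small spheres and use the first part of Lemma \ref{l:average} with
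$T=L$. This gives
$$
 \trace LL^*\le2\int|L^*v|\,dv\le\sqrt{2\trace LL^*}.
$$
So $\trace LL^*\le2$, and therefore $JL<1$ or $LL^*=I$.

\subsection{The spaces $SL(k,\R)/SO(k)$}

Here the projection used for $\HH^n$ in \cite[\S4]{BI13} has a direct analogue.
Realize $X$ as the space of positive definite symmetric $k\times k$ matrices of
determinant $1$. After rescaling, the metric is
$|\dot x|^2=\trace\bigl((x^{-1}\dot x)^2\bigr)$. The dimension is
$n=(k+2)(k-1)/2$. We identify $T_xX$ isometrically with the traceless symmetric
matrices by $\dot x\mapsto x^{-1/2}\dot x\,x^{-1/2}$.

For $s\in S^{k-1}$ put $\hat s=x^{1/2}s/|x^{1/2}s|$. The gradient of the
function $x\mapsto\log\la xs,s\ra$ is $\hat s\otimes\hat s-I/k$, which has norm
$l=\sqrt{1-1/k}$. Define
\begin{gather*}
 \phi_s(y)=\min_{z\in\pd N}\bigl(\log\la f(z)s,s\ra+l\,d_N(z,y)\bigr),\\
 Q(y)=\int_{S^{k-1}}e^{-(k+2)\phi_s(y)/2}\,s\otimes s\,ds,\qquad
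 F=(\det Q)^{1/k}Q^{-1}.
\end{gather*}
The map $F$ is Lipschitz. If $y\in\pd N$ and $x=f(y)$, then in polar coordinates
$Q(y)$ is seen to be proportional to
$\int_{\R^k}e^{-\la xz,z\ra}z\otimes z\,dz$. This is a multiple of $x^{-1}$, so
$F$ extends $f$.

Let $Q$ be differentiable at an interior point $y$, and put $x=F(y)$. The matrix
$x^{1/2}Q(y)x^{1/2}$ is scalar. Hence, up to a positive constant factor,
$x^{1/2}Q(y')x^{1/2}$ equals
$$
 R(y')=\int e^{-(k+2)lG_s(y')/2}\,\hat s\otimes\hat s\,d\mu(s),\qquad
 G_s=\frac{\phi_s-\phi_s(y)}l ,
$$
where $\mu$ is a probability measure and $R(y)=I/k$. The functions $G_s$ are
$1$-Lipschitz. Since $x^{-1/2}Fx^{-1/2}=(\det R)^{1/k}R^{-1}$, the differential
$d_yF$ is the traceless part of $-k\,d_yR$. So it is the differential of
$\int G_s\,w(s)\,d\mu$, where
$$
 w(s)=\frac{k(k+2)l}2\Bigl(\hat s\otimes\hat s-\frac Ik\Bigr),\qquad
 |w(s)|=\frac{k(k+2)l^2}2=n .
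$$
By the second part of Lemma \ref{l:average}, $F$ is a compression. This
completes the proof of Proposition \ref{p:other} and of the theorems.

\end{document}
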